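# A complexity dichotomy for Guarded Monotone SNP and guarded negation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every problem in Guarded Monotone SNP (GMSNP) is in P or NP-complete. This answers a question of Bienvenu, ten Cate, Lutz and Wolter. The dichotomy holds more generally for the problem of extending a database to a model of a fixed guarded negation sentence, and its criterion is decidable. Consequently, every union of conjunctive queries under a guarded or guarded negation ontology is in P or coNP-complete in data complexity. We also confirm the Bodirsky–Pinsker conjecture for CSPs in GMSNP.

## 1. Introduction

A GMSNP sentence over a relational signature $\tau$ has the form $\exists X_1\dots X_r\,\forall\bar x\,\psi$. Here $\psi$ is a conjunction of clauses subject to two conditions:

- $\tau$-atoms and equalities occur only negatively;
- the variables of each positive atom occur together in a negative relational atom of the same clause.

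These sentences describe the problems of colouring the tuples of a structure while avoiding homomorphic images of finitely many coloured patterns. The logic was introduced by Madelaine [20] and by Bienvenu, ten Cate, Lutz and Wolter [8]. The latter asked whether it has a P/NP-complete dichotomy, which would classify the data complexity of querying under guarded ontologies.

### Previous results

For vertex colourings (MMSNP), the dichotomy follows from Feder and Vardi [15], Kun [19], and the theorem of Bulatov [14] and Zhuk [23]. Bodirsky, Madelaine and Mottet [12] gave an algebraic proof. Bodirsky, Knäuer and Starke [11] showed that GMSNP problems are finite unions of CSPs in the scope of the Bodirsky–Pinsker conjecture.

Beyond MMSNP, dichotomies were known for special families. These include orientation and completion problems with forbidden tournaments [9, 10, 16], and edge colourings with forbidden monochromatic odd cycles and cliques [5]. Most recently, Barsukov, Feller, Hadek and Perinti [4] proved the dichotomy for edge colourings of graphs when every forbidden pattern is a clique. For full GMSNP, containment and first-order rewritability are decidable [6], but the dichotomy remained open.

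### New results

The guarded negation fragment GNFO [3] is built from atoms, including equalities, using $\wedge$, $\vee$, $\exists$ and guarded negation $\alpha\wedge\neg\psi$. The guard $\alpha$ is an atom containing all free variables of $\psi$. Constants are allowed.

Fix a GNFO sentence $\varphi$ and a subsignature $\tau$ containing its constants. The problem $\mathrm{Ext}(\varphi,\tau)$ takes a finite $\tau$-structure $D$. It asks whether some model $M$ of $\varphi$ *contains* $D$. This means that the domain of $M$ includes that of $D$, the constants agree, and $R^D\subseteq R^M$ for all $R\in\tau$.

**Theorem 1.** *Every problem $\mathrm{Ext}(\varphi,\tau)$ is in P or NP-complete. The two cases are distinguished by a decidable condition on $(\varphi,\tau)$.*

**Corollary 2.** *Every GMSNP problem is in P or NP-complete. For every GNFO ontology $O$ and union of conjunctive queries $q$, deciding the certain answers to $q$ under $O$ is in P or coNP-complete in data complexity.*

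*Proof.* Write each clause of a GMSNP sentence as a negated existential formula. The first-order part is then in GNFO. It is preserved by passing to substructures and by deleting $\tau$-facts. So $D$ satisfies the GMSNP sentence exactly when a model of the first-order part contains $D$.

For the second claim, apply Theorem 1 to $O\wedge\neg q(\bar c)$, where new constants $\bar c$ name the candidate answer. ∎

This also covers the guarded fragment, whose sentences translate into GNFO [3].

**Theorem 3.** *If $\mathrm{CSP}(\mathbb A)$ is definable in GMSNP, then it is in P or $\mathbb A$ pp-constructs the template of positive 1-in-3-SAT.*

This is the Bodirsky–Pinsker conjecture, in the formulation of [7], for CSPs in GMSNP.

### Method

We start from the *squid extensions* of Bárány, Benedikt and ten Cate [2, Section 3]. Their idea is that gluing fresh copies of a model along guarded tuples is invisible to guarded negation. We use a local version: we build reductions entirely from extensions whose small pieces map into squid extensions. This guarantees that a reduction never creates a forbidden pattern, whatever the shape or arity of the patterns.

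The tractable side uses the reduction to a finite CSP of types, as in [6, 13]. The hard side is an induction on dimension with two cases.

- In the first case, truth values can be sent along long tubes. This is close to the cut-homotopy gadgets of [4] and to the mashup argument of [12, 13].
- In the second case, hardness is already present in the link of one vertex (Lemma 7). We lift it from the link using a pinning lemma (Lemma 6).

Lemmas 6 and 7 are the main new steps.

### Results used

A *Siggers operation* is a 4-ary operation satisfying $g(x,y,z,x)=g(y,x,y,z)$. Besides the theorems of Ramsey and Hales–Jewett, we use the following.

* **(R1)** [14, 23] The CSP of a finite structure with a Siggers polymorphism is in P.
* **(R2)** [18, 22] Let $\mathcal C$ be a clone of idempotent operations on a finite set, with no Siggers operation. Then there is a map $\pi$ assigning to each $n$-ary $f\in\mathcal C$ an index in $[n]$, such that $\pi(\mathrm{pr}_i)=i$ and $\pi(f(g_1,\dots,g_n))=\pi(g_{\pi(f)})$.
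* **(R3)** [1, 21] For finite linearly ordered relational structures $A,B$ and $r\ge1$, there is a finite ordered structure $C$ with the following property. Every $r$-colouring of the induced copies of $A$ in $C$ is constant inside some induced copy of $B$.
* **(R4)** [3; 2, Section 2] Satisfiability of GNFO is decidable.

## 2. Complexes and tame extensions

Let $I$ be a finite set of *parts*. A *complex* $Z$ consists of disjoint finite sets $Z_s$, for $\emptyset\ne s\subseteq I$, and restriction maps $Z_s\to Z_t$, $z\mapsto z|t$, for $\emptyset\neq t\subseteq s$. We require $z|s=z$ and $(z|t)|u=z|u$.

An element $z\in Z_s$ is a *cell* of *shape* $s$. It *avoids* the part $v$ if $v\notin s$. The cells $z|t$ are its *faces*, and they form the *simplex* $\langle z\rangle$. We also allow a formal empty cell, which is a face of every cell and generates the empty complex.

Cells of shape $\{v\}$ are *vertices of part $v$*. Two vertices are adjacent if they lie in a common cell. Different cells may have the same vertices; if this never happens, $Z$ is *simple*.

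Morphisms preserve shapes and commute with restrictions. Given $Z\subseteq Z'$ and $f:Z\to Y$, *gluing* $Z'$ to $Y$ along $f$ gives the pushout $Y\cup_f Z'$. Its cells are $Y\sqcup(Z'\setminus Z)$, and faces in $Z$ are replaced by their $f$-images.

A *$W$-complex* is a complex with a morphism $\mathrm{lab}$ to a complex $W$. Morphisms and gluings of $W$-complexes must preserve labels.

A *squid extension* of a $W$-complex $Z$ is obtained by repeatedly gluing on a labelled simplex along one of its faces, possibly the empty face. A *forest* is a squid extension of the empty complex. Forests are simple.

Forests can be **re-rooted**: a forest $F$ is a squid extension of $\langle z\rangle$ for each of its cells $z$. To see this, let $F$ arise from $F'$ by gluing $\langle y\rangle$ along $y_0$, and use induction. The case $z\in F'$ is immediate. Otherwise, extend $\langle z\rangle$ to $\langle y\rangle$ and then build $F'$ from $\langle y_0\rangle$.

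Fix $m\ge2$. A complex is *small* if it is generated by at most $m$ cells.

**Definition.** An inclusion $Z\subseteq Z'$ of $W$-complexes is *tame*, written $Z\preceq Z'$, if every small $S\subseteq Z'$ has a morphism to a squid extension of $Z$ that is the identity on $S\cap Z$. We call $Z$ *acyclic* if $\emptyset\preceq Z$, that is, if every small subcomplex maps to a forest.

Both notions depend on the labels. It suffices to check connected $S$, and any two vertices of a connected small complex are at distance at most $m$.

Let $w$ be a vertex of part $v$. Its *link* $Z^w$ is the complex with parts $I\setminus\{v\}$ given by
$$(Z^w)_s=\{z\in Z_{s\cup\{v\}}: z|v=w\}.$$
If $w$ has label $c$, then $Z^w$ is a $W^c$-complex.

Conversely, a $W^c$-complex $X$ has a *cone*, the $W$-complex $\mathrm{Cone}(X)$. It has an apex labelled $c$. For each $x\in X_s$ with label $\omega$, it has a *top cell* of shape $s\cup\{v\}$ labelled $\omega$ and a *base cell* of shape $s$ labelled $\omega|s$. There is a natural morphism $\mathrm{Cone}(Z^w)\to Z$.

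**Lemma 4.**

1. *Relabelling along a morphism $W\to W'$ preserves tameness. A $W$-complex that maps to an acyclic one is acyclic. Disjoint unions of acyclic complexes are acyclic.*
2. *If $Z\preceq Z'$ and $f:Z\to Y$, then $Y\preceq Y\cup_fZ'$.*
3. *Tameness is transitive. In particular, tame extensions of acyclic complexes are acyclic.*
4. *Links in acyclic complexes are acyclic. If $X\preceq X'$, then $\mathrm{Cone}(X)\preceq\mathrm{Cone}(X')$. Cones of acyclic complexes are acyclic.*

*Proof.* Item 1 is immediate.

(2) Let $S\subseteq Y\cup_fZ'$ be small. Its generators outside $Y$ generate a small subcomplex of $Z'$. That subcomplex maps to a squid extension $Q$ of $Z$, fixing the cells in $Z$. Together with the identity on $S\cap Y$, this maps $S$ to $Y\cup_fQ$, a squid extension of $Y$.

(3) Let $Z\preceq Z'\preceq Z''$ and let $S\subseteq Z''$ be small. Take $g:S\to Q'$ witnessing $Z'\preceq Z''$.

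Give each simplex added in $Q'$ a *root*. If it is glued to a cell of $Z'$, or to the empty cell, that cell is its root. Otherwise it inherits the root of the simplex that created the cell it is glued to.

For each generator of $S$, take its image if this lies in $Z'$, and otherwise the root of the simplex that created its image. These cells generate a small $S'\subseteq Z'$. The image $g(S)$ lies in a squid extension $Q''$ of $S'$ with $Q''\cap Z'=S'$. Take $g':S'\to Q$ witnessing $Z\preceq Z'$. Then $S\to Q''\to Q\cup_{g'}Q''$ is the required morphism.

(4) Gluing on a simplex either leaves the link of a vertex unchanged or glues a simplex to that link. So links in forests are forests. A nonempty small subcomplex of $Z^w$ equals $S^w$ for some small $S\subseteq Z$. This gives the first claim.

Taking cones preserves squid extensions, and every small subcomplex of a cone lies in the cone of a small subcomplex. This gives the other two claims. ∎

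## 3. A Ramsey lemma

The next lemma is a variant of the locally tree-like Ramsey theorem of Hubička and Nešetřil [17]. We prove it by their method, the iterated partite construction.

**Lemma 5.** *Let $W,U$ be complexes and $Y$ an acyclic $W$-complex. There is an acyclic $W$-complex $R$ with the following property. For every morphism of complexes $\chi:R\to U$ there are a morphism $g:W\to U$ and a label-preserving $e:Y\to R$ such that:*

* *(i) $\chi\circ e=g\circ\mathrm{lab}$;*
* *(ii) for each $\omega\in W$, some cell of $R$ with label $\omega$ has $\chi$-value $g(\omega)$.*

We say that $R$ is *Ramsey for $Y$*, with target $U$.

*Proof.* Add to $Y$ a disjoint simplex for every label. Since $m\ge2$, cells of $Y$ with the same vertices have the same label. Identify such cells. This preserves acyclicity, because forests are simple. So we may assume that $Y$ is simple and uses every label.

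Fix a label $\omega$, of shape $s$, and let $r=|U|$. It suffices to find a simple acyclic $R$ with this property:

> $(*)$ For every $r$-colouring of the $\omega$-labelled cells of $R$, some morphism $Y\to R$ sends all $\omega$-labelled cells to cells of one colour.

Indeed, iterating over all labels gives an $e$ such that $\chi\circ e$ depends only on the label. This defines $g$.

Call a complex *$j$-acyclic* if its small subcomplexes with at most $j$ vertices map to forests. By induction on $j$ we construct a simple $j$-acyclic $R$ satisfying $(*)$. The case $j=m|I|$ proves the lemma.

For $j=0$, regard $Y$ as a relational structure with one relation per label, ordered so that the parts are intervals. All $\omega$-labelled cells induce isomorphic ordered substructures. Apply (R3), and keep only the vertices and tuples that lie in induced copies of $Y$. The result is a simple $W$-complex satisfying $(*)$.

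Now suppose $R$ works for $j$. A *picture* is a simple $(j+1)$-acyclic $W$-complex with a morphism to $R$, called its projection. Let $P_0$ be the disjoint union of one copy of $Y$ for each morphism $Y\to R$, projected by that morphism.

*Claim.* Let $P$ be a picture and $\rho\in R$ a cell labelled $\omega$. There is a picture $P'$ such that every $r$-colouring of its cells over $\rho$ is constant on some projection-preserving copy of $P$.

Let $F\subseteq P$ be the preimage of $\langle\rho\rangle$. Since $R$ is simple, $F$ is *induced*: it contains every cell of $P$ whose vertices it contains. We may assume $F_s\neq\emptyset$.

Let $n$ be the Hales–Jewett number for the alphabet $F_s$ and $r$ colours. Form the complex $H$ with $H_t=(F_t)^n$, projected to $\langle\rho\rangle$ and labelled accordingly. A combinatorial line is a word over $F_s\cup\{*\}$ containing $*$. It embeds $F$ in $H$: for $z\in F_t$, replace $*$ by $z$ and each letter $a$ by $a|t$. The image is induced because $F$ is simple.

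Obtain $P'$ by gluing one copy of $P$ to $H$ along each line. Then $P'$ is simple, each copy is induced, and distinct copies meet only in $H$. The Hales–Jewett theorem gives the colouring property.

Let $S\subseteq P'$ be small, with at most $j+1$ vertices. If $S$ lies in one copy of $P$, it maps to a forest. Otherwise, group the generators outside $H$ by their copy, and let $S_i$ be generated by the $i$-th group. Each $S_i$ has at most $m-1$ generators. It has at most $j$ vertices, because the copies are induced.

Let $\rho_i$ be the face of $\rho$ spanned by the projections of the vertices of $S_i\cap H$. The projection of $S_i$, together with $\langle\rho_i\rangle$, is small and has at most $j$ vertices. So it maps to a forest $F_i$. Glue each $F_i$ to $\langle\rho\rangle$ along $\langle\rho_i\rangle$. By re-rooting, the result is a forest. The maps $S_i\to F_i$ and the projection of $S\cap H$ agree on overlaps, so they map $S$ to this forest. This proves the claim.

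Starting with $P_0$, apply the claim to every $\omega$-labelled $\rho$ in turn. Any colouring of the last picture yields a copy of $P_0$ in which the colour of an $\omega$-labelled cell depends only on its projection. Property $(*)$ of $R$ then selects a monochromatic copy of $Y$ in $P_0$. So the last picture works for $j+1$. ∎

## 4. Templates and pinning

A *template* is an $L$-complex $T$, with labelling $\lambda$. The nonempty fibres of $\lambda$ are its *sorts*. A *colouring* of an $L$-complex is a label-preserving morphism to $T$. Every $T$-complex is an $L$-complex via $\lambda$, and its $T$-labelling is its *standard colouring*.

Let $T^n$ be the $L$-complex of $n$-tuples of cells from a common sort. Its colourings are the $n$-ary *polymorphisms* of $T$. The template is a *core* if every endomorphism, that is, every unary polymorphism, is bijective.

**Link templates.** Let $c$ be a vertex of $T$, of part $v$. We make $T^c$ a template by labelling $x\in(T^c)_s$ with the pair $(\lambda(x),x|s)$. Thus a sort of $T^c$ fixes the whole face opposite $c$.

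An endomorphism $h$ of $T^c$ therefore extends, by the identity, to an endomorphism $h^+$ of $T$. In particular, links of cores are cores.

**Moves.** Let $\chi$ be a colouring of $Z$, and let $z$ be a possibly empty cell of $Z$, of shape $s$. Let $h$ be an automorphism of $T$ that fixes all cells whose shape does not contain $s$. The *move* $(z,h)$ applies $h$ to the colour of every cell that has $z$ as a face.

The result is again a colouring. Indeed, if $y$ contains $z$, then each face of $y$ either contains $z$ or has a colour fixed by $h$.

Two colourings are *equivalent* if a sequence of moves leads from one to the other. A move on a subcomplex can be performed on the whole complex. Equivalent colourings have equivalent restrictions to every subcomplex. Moves generalise switching all edge colours at a vertex, which is known to obstruct simple gadgets [4].

**Constructions.** A *construction* is a functor whose values on objects and morphisms are computable in polynomial time. A $T$-complex *over* $A_0$ is a $T$-complex given with a morphism to $A_0$. Morphisms over $A_0$ commute with these maps. A construction $P$ on such complexes supplies, in particular, morphisms $P(A)\to P(A_0)$.

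**Lemma 6 (Pinning).** *Let $T$ be a core and $A_0$ an acyclic $T$-complex. There is a construction assigning to each $T$-complex $A$ over $A_0$ a tame extension $A\preceq P(A)$ of $T$-complexes with the following property. The restriction to $A$ of any colouring of $P(A)$ is equivalent to the standard colouring.*

*Proof.* We use induction on $|I|$. The case $I=\emptyset$ is trivial.

We maintain a construction of a tame extension $A\preceq Y$ and a subcomplex $B\subseteq Y$ such that:

> $(\dagger)$ Every colouring of $Y$ that is standard on $B$ is equivalent on $A$ to the standard colouring.

Initially $Y=B=A$. We first push $B$ far away from $A$, and then control it with Lemma 5.

Write $Y_0,B_0$ for the complexes obtained from the input $A_0$. They are fixed and acyclic, and there is a morphism $p:Y\to Y_0$ with $p(B)\subseteq B_0$.

*The step for a part $v$.* For each vertex $c$ of $T$ of part $v$, fix an acyclic $T^c$-complex $R_c$ that is Ramsey for the empty complex. As target use the complex $U$ with $U_s=T_{s\cup\{v\}}$.

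Let $w$ be a vertex of $B$ of part $v$, with label $c$. The link $B^w$ lies over the fixed acyclic complex $B_0^{p(w)}$. The induction hypothesis for $T^c$ gives a construction $P_{p(w)}$. Put
$$X_w=P_{p(w)}(B^w)\sqcup R_c .$$

Obtain $Y^+$ by gluing $\mathrm{Cone}(X_w)$ to $Y$ along $\mathrm{Cone}(B^w)\to B$, for every such $w$. By Lemma 4, $A\preceq Y^+$. Let $B^+$ consist of those cells of $B$, and those new cells, that avoid $v$. This is again a construction.

To check $(\dagger)$, let $\chi$ be a colouring of $Y^+$ that is standard on $B^+$. Fix $w$ as above and put $c'=\chi(w)$.

We first show that $c'=c$. The colours of the top cells over $R_c$ form a morphism $R_c\to U$, and the base cells have their standard colours. Lemma 5(ii) gives a morphism $g:T^c\to U$ such that, for $x\in(T^c)_s$,
$$\lambda(g(x))=\lambda(x),\qquad g(x)|s=x|s,\qquad g(x)|v=c'.$$
Extend $g$ by $c\mapsto c'$ and by the identity on all cells not containing $c$. This is an endomorphism of $T$ that sends both $c$ and $c'$ to $c'$. Since $T$ is a core, $c'=c$.

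It follows that the colours of the top cells form a colouring of $X_w$ in the template $T^c$. By induction, a sequence of moves makes its restriction to $B^w$ standard.

Each such move $(z,h)$ is effected in $Y^+$ by the move $(z,h^+)$, where the empty cell of the link is read as $w$. That move changes only cells properly containing $w$. Hence the moves for different vertices $w$ do not interfere. Together they make $\chi$ standard on $B$. So $(\dagger)$ for $(Y,B)$ implies $(\dagger)$ for $(Y^+,B^+)$.

*Iteration.* A *round* performs the step once for each part. After a round, every vertex of $B$ was created during that round. A cell created in round $i$ has only vertices from rounds $i-1$ and $i$, where $A$ counts as round $0$. Perform $m+1$ rounds. Then $A$ and $B$ are at distance greater than $m$ in $Y$.

*Anchoring.* Fix an acyclic $T$-complex $R$ that is Ramsey for $Y_0$, with target $T$. For every label-preserving $e:Y_0\to R$, take a copy $Y_e$ of $Y$. At least one such $e$ exists, because $R$ has its standard colouring.

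Identify the copies of $A$ in all the $Y_e$, obtaining $\widehat Y$. By Lemma 4, $A\preceq\widehat Y$. Define $P(A)$ by gluing $\widehat Y$ to $R$, attaching the copy of $B$ in $Y_e$ along $e\circ p$. There are constantly many steps and copies, so $P$ is a construction.

Let $S\subseteq P(A)$ be small and connected. If $S$ meets $A$, then it misses $R$. It is then a subcomplex of $\widehat Y$, and maps as required. If $S$ misses $A$, it maps to $R$ by the identity on $R$ and by $e\circ p$ on each $Y_e$. It therefore maps to a forest. Thus $A\preceq P(A)$.

Finally, let $\chi$ colour $P(A)$. Lemma 5 gives $e$ and an endomorphism $g$ of $T$ with $\chi\circ e=g\circ\mathrm{lab}$. Since $T$ is a core, $g$ is an automorphism, and applying $g^{-1}$ everywhere is a move. The pullback of $g^{-1}\chi$ to $Y_e$ is standard on $B$. Now apply $(\dagger)$. ∎

## 5. An algebraic alternative

**Lemma 7.** *Let $T$ be a core with no Siggers polymorphism. At least one of the following holds.*

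**(A)** *There is a map $\xi$, assigning to each $n$-ary polymorphism an index in $[n]$, such that:*

* *if $g'(x_1,\dots,x_r)=g(x_{\mu(1)},\dots,x_{\mu(n)})$, then $\xi(g')=\mu(\xi(g))$;*
* *for each part $v$, binary polymorphisms that agree on all cells avoiding $v$ have the same $\xi$-value.*

**(B)** *Some link template $T^c$ has no Siggers polymorphism.*

*Proof.* For a polymorphism $g$ of a core, put $\hat g=h^{-1}\circ g$, where $h(x)=g(x,\dots,x)$. Then $\hat g$ is idempotent, and it is Siggers if $g$ is.

The idempotent polymorphisms of $T$ form a clone $\mathcal C$, which acts faithfully on the product of the sorts. Take $\pi$ from (R2). For $(a,b)\in T^2$ and $j=1,2$, put
$$S_j(a,b)=\{f(a,b): f\in\mathcal C\text{ binary},\ \pi(f)=j\}.$$
Call $(a,b)$ a *witness* if these two sets are disjoint. In that case $a\ne b$, and $(b,a)$ is also a witness.

Suppose that for every part $v$ some witness avoids $v$. Then $\xi(g)=\pi(\hat g)$ satisfies (A). So assume that, for some part $v$, no witness avoids $v$. We prove (B).

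*Step 1: operations that differ only above a vertex of part $v$.* Choose binary $p_1,p_2\in\mathcal C$ with $\pi(p_j)=j$ such that the image of $(p_1,p_2):T^2\to T^2$ is as small as possible. The image contains the diagonal.

Every other pair $(a,b)$ in the image is a witness. Otherwise there are $f_1,f_2\in\mathcal C$ with $\pi(f_j)=j$ and $f_1(a,b)=f_2(a,b)=d$. Composing with $(f_1,f_2)$ would identify $(a,b)$ with $(d,d)$ and shrink the image. In particular, $p_1$ and $p_2$ agree on cells avoiding $v$.

There is no witness $(a,b)$ of shape $\{v\}$. Given one, define $f$ to be $p_1$ on cells of $T^2$ containing $(a,b)$, and $p_2$ on all other cells. Then $f\in\mathcal C$, because $p_1$ and $p_2$ agree on cells avoiding $v$. The witness $(a,b)$ gives $\pi(f)=1$, while the witness $(b,a)$ gives $\pi(f)=2$.

Call a cell *low* if it avoids $v$ or has shape $\{v\}$. We have shown that $p_1$ and $p_2$ agree on low cells. Since $p_1\ne p_2$, the image contains a witness $(a_0,b_0)$. The cells $a_0$ and $b_0$ are not low and have the same low faces. So they lie in one sort of $T^c$, where $c=a_0|v$. Write $S_j=S_j(a_0,b_0)$. By idempotence, both sets lie in that same sort.

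For every power of two $n$, there are $n$-ary $q_1,\dots,q_n\in\mathcal C$ that agree on low cells and satisfy $\pi(q_i)=i$. To pass from $n$ to $2n$, use the operations $p_j(q_i(\bar x),q_i(\bar y))$.

*Step 2: composing with a polymorphism of the link.* Suppose, for a contradiction, that $T^c$ has a Siggers polymorphism $g$. We may take it idempotent. For $\bar\imath\in[n]^4$ define
$$F_{\bar\imath}(\bar x)=\begin{cases} g(q_{i_1}(\bar x),\dots,q_{i_4}(\bar x))&\text{if }q_1(\bar x)\in T^c,\\ q_1(\bar x)&\text{otherwise.}\end{cases}$$
In the first case the four arguments lie in one sort of $T^c$, and the value has the same low faces as $q_1(\bar x)$. Hence $F_{\bar\imath}\in\mathcal C$. Put $\psi(\bar\imath)=\pi(F_{\bar\imath})\in[n]$.

For $J\subseteq[n]$, let $\bar x^J$ have $a_0$ in the positions in $J$ and $b_0$ elsewhere. For every $n$-ary $f\in\mathcal C$, the value $f(\bar x^J)$ lies in $S_1$ if $\pi(f)\in J$, and in $S_2$ otherwise. Define $\gamma_J:[n]\to S_1\cup S_2$ by $\gamma_J(i)=q_i(\bar x^J)$. Then
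$$\gamma_J(i)\in S_1\iff i\in J,\tag{1}$$
$$g(\gamma_J(i_1),\dots,\gamma_J(i_4))\in S_1\iff\psi(\bar\imath)\in J.\tag{2}$$
The sets $S_1,S_2$ do not depend on $n$.

*Step 3: a large set on which $\psi$ returns one of its arguments.* Fix $N$, put $N'=N|S_1|$, and take $n>N'^{\,5}+4$.

Choose a uniformly random $N'$-element set $V'\subseteq[n]$. The expected number of $\bar\imath\in(V')^4$ with $\psi(\bar\imath)\in V'\setminus\{i_1,\dots,i_4\}$ is at most $N'^{\,5}/(n-4)<1$. Fix a $V'$ with no such tuple.

By (1), $\gamma_{V'}$ is constant, with value in $S_1$, on some $N$-element set $V\subseteq V'$. For $\bar\imath\in V^4$, idempotence of $g$ and (2) give $\psi(\bar\imath)\in V'$. Therefore $\psi(\bar\imath)\in\{i_1,\dots,i_4\}$.

*Step 4: the contradiction.* Colour each increasing tuple $\bar\imath\in V^4$ by its set of patterns
$$\{(\gamma_J(i_1),\dots,\gamma_J(i_4)):J\subseteq[n]\}.$$
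The number of colours is bounded independently of $N$ and $n$. For large $N$, Ramsey's theorem gives a homogeneous set of size $8|S_1||S_2|$.

Split this set into consecutive pairs, and let $J$ consist of their first members. By (1) and the pigeonhole principle, four of the pairs have the same $\gamma_J$-values $(a,b)\in S_1\times S_2$. Choosing one member from each of these four pairs realises any desired pattern in $\{a,b\}^4$. By homogeneity, one fixed increasing tuple $\bar\imath$ realises all these patterns as $J$ varies.

By Step 3, $\psi(\bar\imath)=i_l$ for some $l$. Equations (1) and (2) now give, for all $\bar y\in\{a,b\}^4$,
$$g(\bar y)\in S_1\iff y_l=a .$$
The two sides of the Siggers identity have different variables in position $l$. Substituting $a$ for one of them and $b$ for the remaining variables contradicts the identity. ∎

## 6. Hardness on acyclic instances

An instance $\Phi$ of positive 1-in-3-SAT has finitely many variables and clauses, and each clause lists three variables. It is satisfiable if some assignment makes exactly one position of each clause true. This problem is NP-complete.

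Morphisms of instances map variables to variables and clauses to clauses, respecting positions. Every instance has a unique morphism to the instance $\Phi_0$ with one variable and one clause.

**Theorem 8.** *Let $T$ be a core with no Siggers polymorphism. There is a construction $\Phi\mapsto Z_\Phi$ of $L$-complexes such that:*

* *(H1) $Z_{\Phi_0}$ is an acyclic $L$-complex;*
* *(H2) if $\Phi$ is satisfiable, some colouring makes $Z_\Phi$ an acyclic $T$-complex;*
* *(H3) if $Z_\Phi$ has any colouring, then $\Phi$ is satisfiable.*

*Proof.* We use induction on $|I|$. For $I=\emptyset$ the hypothesis cannot hold. Apply Lemma 7.

### Case (A)

All applications of Lemma 5 in this case have target $T$.

*Tubes.* Let $C$ be the complex whose cells of shape $s$ are the pairs $(x,\eta)$, where $x\in(T^2)_s$ and $\eta:s\to\{0,\dots,m+1\}$ satisfies $\max\eta-\min\eta\le1$. We call $\eta$ the height.

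Let $Y$ be an acyclic $C$-complex that is Ramsey for the empty complex. Its *lower end* and *upper end* consist of the cells of constant height $0$ and $m+1$, respectively. They are at distance greater than $m$. Forgetting heights makes $Y$ an acyclic $T^2$-complex.

*Claim.* Let $g,g'$ be binary polymorphisms. If a colouring of $Y$ equals $g\circ\mathrm{lab}$ on the lower end and $g'\circ\mathrm{lab}$ on the upper end, then $\xi(g)=\xi(g')$.

Lemma 5(ii) gives a colouring $G$ of $C$ that equals $g$ at height $0$ and $g'$ at height $m+1$. Each $\eta:I\to\{0,\dots,m+1\}$ with $\max\eta-\min\eta\le1$ defines a polymorphism $G_\eta(x)=G(x,\eta|s)$, for $x$ of shape $s$.

Raise $\eta$ from $0$ to $m+1$, level by level and one part at a time. Changing $\eta(v)$ does not affect $G_\eta$ on cells avoiding $v$. So $\xi(G_\eta)$ never changes, which proves the claim.

*The construction.* For $i=1,2,3$, let $\mu_i:T^2\to T^3$ send $(a,b)$ to the triple with $a$ in position $i$ and $b$ elsewhere. Let $Y_i$ be $Y$ relabelled along $\mu_i$. Fix an acyclic $T^2$-complex $R_2$ that is Ramsey for $Y$. Fix an acyclic $T^3$-complex $R_3$ that is Ramsey for $Y_1\sqcup Y_2\sqcup Y_3$.

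Take a copy of $R_2$ for each variable and a copy of $R_3$ for each clause. Call these copies *hubs*.

Suppose the variable $x$ occupies position $i$ of the clause $\kappa$. For every pair of label-preserving morphisms $e:Y\to R_2$ and $e':Y_i\to R_3$, add a fresh copy of $Y$, called a *tube*. Glue its lower end to the hub of $x$ along $e$, and its upper end to the hub of $\kappa$ along $e'$. These gluings preserve $L$-labels. The result is $Z_\Phi$.

*(H3).* Given a colouring, Lemma 5 provides a binary polymorphism $g_x$ and a morphism $e$ in each variable hub. It provides a ternary polymorphism $g_\kappa$ and morphisms $e'_1,e'_2,e'_3$ in each clause hub.

If $x$ occupies position $i$ of $\kappa$, apply the claim to the tube for $(e,e'_i)$. This gives $\xi(g_x)=\xi(g_\kappa\circ\mu_i)$. The right side is $1$ exactly when $\xi(g_\kappa)=i$. So making $x$ true exactly when $\xi(g_x)=1$ satisfies $\Phi$.

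*(H1) and (H2).* Distinct hubs are at distance greater than $m$. So a connected small subcomplex $S$ meets at most one hub.

If it meets a hub, map it into that hub, using on each tube the morphism $e$ or $e'$ by which the tube is attached there. This is possible because $e$ and $e'$ are defined on the entire tube. If $S$ meets no hub, it lies in one tube and maps to a hub by $e$. Hubs are acyclic, so $Z_\Phi$ is an acyclic $L$-complex. This gives (H1).

Given a satisfying assignment, colour the hub and tubes of $x$ by the first coordinate of their labels if $x$ is true, and by the second otherwise. Colour the hub of a clause by the coordinate of its true position. Every $e$ and $e'$ then preserves colours on the entire tube. So this is a colouring, and the same argument shows that it makes $Z_\Phi$ an acyclic $T$-complex.

### Case (B)

The template $T^c$ is a core with fewer parts and no Siggers polymorphism. Let $\Phi\mapsto X_\Phi$ be its construction. Cells of $X_\Phi$ carry labels $(\ell,y)$, with $\ell\in L$ and $y\in T$. The first components make $\mathrm{Cone}(X_\Phi)$ an $L$-complex, with apex labelled $\lambda(c)$.

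Let $A_\Phi\subseteq\mathrm{Cone}(X_\Phi)$ consist of the apex and all base cells. Make it a $T$-complex by labelling the apex $c$ and each base cell with its second component $y$. It lies over $A_{\Phi_0}$, which is acyclic by (H1) and Lemma 4(1).

Apply Lemma 6, and let $Z_\Phi$ be the $L$-complex obtained by gluing $P(A_\Phi)$ to $\mathrm{Cone}(X_\Phi)$ along $A_\Phi$.

*(H1).* By Lemma 4, $Z_{\Phi_0}$ is a tame extension of the cone of an acyclic complex. So it is acyclic.

*(H2).* Choose a colouring that makes $X_\Phi$ an acyclic $T^c$-complex. Its cone is then an acyclic $T$-complex. By the definition of the sorts of $T^c$, the cone's labelling is standard on $A_\Phi$. Use the standard colouring on $P(A_\Phi)$. Lemma 4(2) and (3) show that $Z_\Phi$ is an acyclic $T$-complex.

*(H3).* Given a colouring of $Z_\Phi$, Lemma 6 provides moves that make it standard on $A_\Phi$. Perform them on all of $Z_\Phi$. The colours of the top cells now form a colouring of $X_\Phi$ in $T^c$. Hence $\Phi$ is satisfiable. ∎

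## 7. Proof of Theorem 1

### 7.1 Normal form

We allow nullary relations and empty structures, and count $\top$, $\bot$ and $x=x$ as atoms.

First remove the constants. The input determines which constants are equal. Fix that information. Represent a structure by its unnamed elements, with one relation for each way of filling some positions of an old relation with constants. Translate $\exists x\,\psi$ as $\exists x\,\psi\vee\bigvee_c\psi[c/x]$, and replace equalities involving constants by their truth values. Each guard remains a guard or becomes false.

Also fix the nullary facts of the input and add them to $\varphi$. This splits the problem into finitely many subproblems, whose inputs are easy to distinguish. It suffices to classify each one. So assume that there are no constants and that $\tau$ has no nullary relations.

Replace $x=y\wedge\neg\psi(x,y)$ by $x=y\wedge(x=x\wedge\neg\psi(x,x))$. Then, working from the inside out, replace each $\alpha\wedge\neg\psi$ by a new atom $Q(\bar x)$ on the variables of $\alpha$. Add the axioms
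$$\forall\bar x\,(Q\to\alpha\wedge\neg\psi),\qquad\forall\bar x\,(\alpha\to Q\vee\psi).$$
This does not change the problem. Now $\varphi$ is a conjunction of sentences
$$\forall\bar x\,(\alpha(\bar x)\to\beta(\bar x)).\tag{3}$$
Here $\alpha$ is a relational atom, $x=x$ or $\top$, and contains all of $\bar x$. The formula $\beta$ is a Boolean combination of equalities and conjunctive queries without nontrivial equalities.

Let $k\geq1$ bound all arities and the number of variables in each of these queries. From now on, a *query* is a conjunctive query without nontrivial equalities in which at most $k$ variables occur, free or bound. Let $m$ be one more than the number of atoms in $k$ variables.

### 7.2 Types and the gluing of models

The *type* of a tuple of at most $k$ distinct elements in a model of $\varphi$ is the set of queries it satisfies. The type of the empty tuple is the model's *global type*. There are finitely many types.

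Let $K$ be the class of yes-instances. Let $K_\theta$ consist of those contained in a model of global type $\theta$.

For a $\tau$-structure $E$ on $[j]$, where $1\le j\le k$, let $\mathcal T_\theta(E)$ be the set of types of $j$-tuples that occur in models of global type $\theta$ and include all facts of $E$. Restriction to a nonempty subset $u\subseteq[j]$, renumbered increasingly, gives a map $\mathcal T_\theta(E)\to\mathcal T_\theta(E|u)$. Call this finite system $\mathcal T_\theta$.

A *morphism* $\mathcal T_\theta\to\mathcal T_{\theta'}$ is a family of maps $\mathcal T_\theta(E)\to\mathcal T_{\theta'}(E)$ commuting with restrictions. A *Siggers family* is a family of Siggers operations on the sets $\mathcal T_\theta(E)$ commuting with restrictions.

For a finite linear order $I$, define a template $T_\theta[I]$. Its cells of shape $s$, for $|s|\le k$, are the triples $(s,E,t)$ with $E$ on $[|s|]$ and $t\in\mathcal T_\theta(E)$. The label of such a cell is $(s,E)$.

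A complex $Z$ with labels $(s,E)$ defines a database $D(Z)$ on its vertices: place a copy of $E$ on the ordered vertices of each cell. A model of global type $\theta$ containing $D(Z)$ gives a colouring of $Z$ in $T_\theta[I]$, by taking types. The squid argument of [2] gives the following converse.

**Lemma 9.** *Let $Z$ be a $T_\theta[I]$-complex in which every small subcomplex with at most $k$ vertices maps to a forest. Then $D(Z)\in K_\theta$.*

*Proof.* For each cell $z$, choose a model $M_z$ in which the vertices of $z$ realise the type in its label. For the empty cell, choose a model of global type $\theta$. Make all other elements of these models private to them. Their union $M$ contains $D(Z)$.

We claim that a query holds of a tuple from $M_{z_0}$ in $M$ exactly when it holds in $M_{z_0}$. This suffices. Every true guard in $M$ is true in some $M_z$, so $M$ satisfies (3). The empty cell shows that $M$ has global type $\theta$.

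Only one direction of the claim needs proof. Let $H$ be the set of facts used by a match of a query in $M$. It has at most $k$ elements and at most $m-1$ facts. We must map $H$ into $M_{z_0}$, fixing the elements already there.

Partition $H$ into blocks $H_z$ of facts from $M_z$. Let $z'$ be the face of $z$ spanned by its vertices that occur in $H$. The cells $z'$ for nonempty blocks, together with $z_0'$, generate a small subcomplex with at most $k$ vertices. Let $f$ map it to a forest $F$. Re-root $F$ at $f(z'_0)$.

For $z\ne z_0$, rename the vertices in $H_z$ by $f$ and assign this block to the cell $f(z')$. Call its other elements *bound*. Two properties hold:

* Each bound element occurs in only one block.
* Each block, read as a query with its bound elements quantified, belongs to the type of its assigned cell.

Remove the simplices of $F$ in reverse order of attachment. Suppose $\langle y\rangle$ was attached along $y_0$. Merge all blocks assigned to faces of $y$. The merged query has at most $k$ variables. It belongs to the type of $y$, because that type is realised in a model.

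The vertices of $y$ outside $y_0$ occur in no other block. Declare them bound and assign the merged block to $y_0$. Both properties are preserved.

At the end, merge the remaining blocks. The resulting query belongs to the type of $f(z'_0)$, which is the type of $z'_0$. Thus $\bigcup_{z\ne z_0}H_z$ maps into $M_{z_0}$, fixing the vertices of $z'_0$. These are the only elements it can share with $M_{z_0}$. Extend the map by the identity on $H_{z_0}$. ∎

Order an input $D$ arbitrarily. Lemma 9 gives the following description.

> $(\ddagger)$ $D\in K_\theta$ if and only if one can choose $t_u\in\mathcal T_\theta(D|u)$, for all nonempty sets $u$ of at most $k$ elements, compatibly with restrictions.

A model supplies such a choice. Conversely, a choice defines a complex whose parts are the elements of $D$, with one cell for each $u$. Every subcomplex with at most $k$ vertices lies in a simplex, so Lemma 9 applies.

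By $(\ddagger)$, $K$ is in NP. Moreover, a morphism $\mathcal T_\theta\to\mathcal T_{\theta'}$ implies $K_\theta\subseteq K_{\theta'}$.

Preorder the global types by the existence of such morphisms. Let $\Theta$ contain one representative of each maximal equivalence class. Then $K=\bigcup_{\theta\in\Theta}K_\theta$, and there are no morphisms between distinct members of $\Theta$.

**Criterion.** *If $\mathcal T_\theta$ has a Siggers family for every $\theta\in\Theta$, then $K$ is in P. Otherwise $K$ is NP-complete.*

This condition is decidable. By (R4) we can compute the types: name a tuple by distinct constants, and test each complete list of queries and negated queries for consistency with $\varphi$. The empty structure is checked directly. The rest is a finite search.

### 7.3 The tractable case

Condition $(\ddagger)$ is a polynomial-size instance of a finite-domain CSP. The domain is the disjoint union of the sets $\mathcal T_\theta(E)$. The relations are these sets and the graphs of the restriction maps.

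Extend a Siggers family to the whole domain by giving a fixed value to all tuples that meet more than one of these sets. This is a polymorphism, because each coordinate of each relation ranges within one set. It is Siggers, because both sides of the identity use the same variables.

By (R1), each $K_\theta$ with $\theta\in\Theta$ is in P. So is their union.

### 7.4 The hard case

Suppose that $\mathcal T_\theta$ has no Siggers family, for some $\theta\in\Theta$. For sufficiently large $I$:

1. $T_\theta[I]$ has no Siggers polymorphism.
2. For $\theta'\in\Theta\setminus\{\theta\}$, there is no label-preserving morphism $T_\theta[I]\to T_{\theta'}[I]$.

Indeed, either kind of map assigns to each shape $s$ a family of functions indexed by $E$. The number of possible families is bounded independently of $I$. Ramsey's theorem gives a $k$-element subset of $I$ within which the family depends only on $|s|$. This would be a Siggers family, or a morphism $\mathcal T_\theta\to\mathcal T_{\theta'}$.

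For each $\theta'\in\Theta\setminus\{\theta\}$, apply Lemma 5 with $W=T_\theta[I]$, $U=T_{\theta'}[I]$ and $Y=\emptyset$. By item 2 and Lemma 5(ii), the resulting acyclic complex has no colouring in $T_{\theta'}[I]$. Let $R$ be the disjoint union of these complexes.

Let $T$ be the image of an endomorphism of $T_\theta[I]$ whose image is smallest. It is a core. It has no Siggers polymorphism, since composing one with that endomorphism would contradict item 1. Apply Theorem 8 to $T$ and set
$$D_\Phi=D(Z_\Phi\sqcup R).$$

If $\Phi$ is satisfiable, (H2) and Lemma 9 give $D_\Phi\in K_\theta$.

Conversely, suppose $D_\Phi\in K$. The complex $R$ excludes every member of $\Theta$ except $\theta$, so $D_\Phi\in K_\theta$. Hence $Z_\Phi$ has a colouring in $T_\theta[I]$, and therefore in $T$. By (H3), $\Phi$ is satisfiable.

Thus $\Phi\mapsto D_\Phi$ is a polynomial-time many-one reduction. This proves the criterion and Theorem 1. ∎

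## 8. Proof of Theorem 3

A *pp-power* of $\mathbb A$ is a structure on some $A^d$ whose relations are definable in $\mathbb A$ by primitive positive formulas. The structure $\mathbb A$ *pp-constructs* every structure homomorphically equivalent to one of its pp-powers [7].

Suppose $K=\mathrm{CSP}(\mathbb A)$ falls in the hard case. We first check that $\Phi\mapsto D_\Phi$ preserves colimits of finite connected diagrams.

Colimits of complexes are computed separately in each shape. So this property holds for constant functors, for taking a cone or its base, and for keeping the cells that avoid a part. It is preserved by composition and by taking finite colimits of functors.

It also passes from functors $X_{w_0}$ to the functor
$$B\longmapsto\bigsqcup_{w\in B_{\{v\}}}\mathrm{Cone}\bigl(X_{p(w)}(B^w)\bigr).$$
Indeed, the representatives of a vertex $w$ in a colimit form a connected diagram, and the link of $w$ is the colimit of their links.

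The construction in Lemma 6 uses only these operations, so it has the property by induction. Case (A) of Theorem 8 glues together fixed complexes indexed by variables and by clauses. Case (B) uses a cone and Lemma 6. Finally, $Z\mapsto D(Z)$ preserves colimits. This completes the check.

Let $D_{\rm var}$ be the database for a single variable with no clauses. Let $D_{\rm cl}$ be the database for one clause on three distinct variables. There are three induced maps $\iota_1,\iota_2,\iota_3:D_{\rm var}\to D_{\rm cl}$. For connected $\Phi$, the database $D_\Phi$ is obtained by gluing copies of these two databases along these maps, as prescribed by $\Phi$.

Let $\mathbb B$ have as its domain all maps from the domain of $D_{\rm var}$ to $A$. Give it the ternary relation
$$\{(h\iota_1,h\iota_2,h\iota_3): h:D_{\rm cl}\to\mathbb A\text{ a homomorphism}\}.$$
This is a pp-power of $\mathbb A$. For connected $\Phi$ with at least one clause,
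$$\Phi\to\mathbb B\iff D_\Phi\to\mathbb A\iff\Phi\text{ is satisfiable}.$$

The 1-in-3 template is itself a connected satisfiable instance, so it maps to $\mathbb B$. Every finite substructure of $\mathbb B$ is satisfiable, component by component. By compactness, $\mathbb B$ maps to the 1-in-3 template. The two structures are therefore homomorphically equivalent. ∎
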